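\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^n}
\newcommand{\Hm}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Yau's sharp dimension estimate in large degree]
{Yau's sharp dimension estimate for harmonic functions in large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Yau asked whether, among manifolds with nonnegative Ricci curvature, Euclidean space carries the most harmonic functions of polynomial growth of a given integer degree. Recent counterexamples show that this can fail in arbitrarily large degrees. We prove that it holds in all integer degrees $q\ge q_0(N)$ on every $RCD(0,N)$ space which has a unique tangent cone at infinity or does not have Euclidean volume growth, with equality only for $\R^N$. This covers manifolds with nonnegative sectional curvature in every dimension. The main step is a comparison between the eigenvalue counting function of an $RCD(n-1,n)$ space and that of the round sphere.
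\end{abstract}
\maketitle

\section{Introduction}

The $RCD(K,N)$ condition \cite{AGS,EKS} expresses, for a metric measure space, that the Ricci curvature is at least $K$, the dimension is at most $N$, and the heat flow is linear. It holds for Riemannian manifolds with these bounds, for their limits, and for Alexandrov spaces \cite{Pet}. Hua, Kell and Xia \cite{HKX} extended the basic theory of harmonic functions to this class. In particular they proved the Cheng--Yau gradient estimate and a dimension estimate, of optimal order, for harmonic functions of polynomial growth. The present paper is concerned with the sharp form of that dimension estimate.

We first fix the framework. Let $N\ge3$ be an integer, let $(X,d,m)$ be an $RCD(0,N)$ space, and let $o\in X$. Put
\[
H^q(X)=\{u:\ \Delta u=0\text{ on }X,\ |u(x)|\le C(1+d(x,o))^q\text{ for some }C\}.
\]
The \emph{asymptotic volume ratio} of $X$ is
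\[
\theta(X)=\lim_{R\to\infty}\frac{\Hm^N(B_R(o))}{\omega_NR^N}\in[0,1],
\]
where $\Hm^N$ is the Hausdorff measure and $\omega_N$ is the volume of the unit ball of $\R^N$. A \emph{tangent cone at infinity} is a pointed limit of $(X,d/R_i,o)$ with $R_i\to\infty$. It is \emph{unique} if all such limits are isometric as pointed spaces.

\medskip

Yau \cite{Yau} raised two questions about complete $N$-manifolds with nonnegative Ricci curvature. The first was whether $H^q(X)$ is finite dimensional. Colding and Minicozzi \cite{CM97} proved that it is. The bound $\dim H^q(X)\le C(N)q^{N-1}$ was obtained in \cite{CM98,Li}, and for $RCD(0,N)$ spaces in \cite{HKX}. The second question was whether, for integers $q$,
\begin{equation}\label{yau}
\dim H^q(X)\le\dim H^q(\R^N).
\end{equation}
Li and Tam \cite{LT89} proved \eqref{yau} for $q=1$, and the case of surfaces is due to Li--Tam \cite{LT91} and Kasue \cite{Ka}. Donnelly \cite{Do} showed that \eqref{yau} can fail if $q$ is not an integer. Li and Wang \cite{LW} proved a sharp asymptotic bound under nonnegative sectional curvature. Huang \cite{Hu} obtained Weyl type asymptotics for manifolds with $\theta>0$ and a unique tangent cone at infinity. His results give \eqref{yau} beyond a degree that depends on the manifold.

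There have been several developments in 2026. Lin, Wang and Xu \cite{LWX} proved \eqref{yau} for three-manifolds with nonnegative sectional curvature and $\theta>0$, by means of an eigenvalue comparison on two-spheres. Cai and Lai \cite{CL} treated locally conformally flat manifolds. On the other hand, \eqref{yau} was disproved in \cite{OA1} by a manifold whose tangent cone at infinity is not unique. By \cite{OA2}, it fails already in dimension three, for any prescribed $\theta\in(4/9,1)$ and every sufficiently large integer $q$. To our knowledge, the question has remained open for nonnegative sectional curvature whenever $N\ge4$ and $q\ge2$.

Our main theorem says that in large degree \eqref{yau} can fail only if $\theta>0$ and the tangent cone at infinity is not unique. The threshold for the degree does not depend on the space.

\begin{thm}[Sharp dimension estimate]\label{t:main}
Let $N\ge3$ be an integer and $0<\gamma<1$. There is $q_0=q_0(N,\gamma)$ with the following property. Let $X$ be an $RCD(0,N)$ space and $\theta=\theta(X)$. Assume that $\theta=0$, or that $X$ has a unique tangent cone at infinity. Then for every integer $q\ge q_0$,
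\[
\dim H^q(X)\le\big(\theta+\gamma(1-\theta)\big)\dim H^q(\R^N).
\]
\end{thm}

\begin{cor}[Yau's second question]\label{c:yau}
There are $q_0(N)$ and $\eps_0(N)>0$ such that the following holds. Let $X$ be a complete $N$-manifold with nonnegative sectional curvature, or an $N$-dimensional Alexandrov space with nonnegative curvature, or more generally any space as in Theorem \ref{t:main}. Then
\begin{enumerate}[(a)]
\item \eqref{yau} holds for every integer $q\ge q_0(N)$, and equality for one such $q$ implies that $X$ is isometric to $\R^N$;
\item \eqref{yau} holds for every integer $q\ge0$ if $\theta(X)\ge1-\eps_0(N)$.
\end{enumerate}
\end{cor}

The examples of \cite{OA2} show that both (a) and (b) are false if the assumption on the tangent cone is dropped. The factor $\theta$ in Theorem \ref{t:main} cannot be lowered, by Weyl's law on metric cones. The corollary also applies to Ricci-flat manifolds with Euclidean volume growth and one tangent cone with smooth cross section, because that cone is then unique \cite{CM14}. We do not settle the finitely many degrees $2\le q<q_0(N)$ when $\theta<1-\eps_0(N)$, and our $q_0$ is not effective.

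\medskip

Theorem \ref{t:main} is derived from a spectral statement, which is new also for smooth closed manifolds with $\mathrm{Ric}\ge n-1$ and $n\ge3$. For a compact space $\Sigma$, let $\cN_\Sigma(\lambda)$ be the number of eigenvalues of $-\Delta$ in $[0,\lambda]$, counted with multiplicity. Put $\theta(\Sigma)=\Hm^n(\Sigma)/\vol(\Sp)$.

\begin{thm}[Eigenvalue comparison]\label{t:spec}
Let $n\ge2$ be an integer and $0<\gamma<1$. There is $q_0(n,\gamma)$ such that for every $RCD(n-1,n)$ space $\Sigma$ and every integer $q\ge q_0$,
\[
\cN_\Sigma\big(q(q+n-1)\big)\le\big(\theta(\Sigma)+\gamma(1-\theta(\Sigma))\big)\,\cN_{\Sp}\big(q(q+n-1)\big).
\]
\end{thm}

If $\theta(\Sigma)$ stays away from $1$, this follows from a uniform version of Weyl's law. The difficulty is the case in which $\eps\approx1-\theta(\Sigma)$ is small. The gain in the leading term of Weyl's law then has order $\eps q^n$. It may be far smaller than the remainder, which has order $q^{n-1}$ even on the round sphere. Moreover, the metric has no uniform regularity, and individual eigenvalues may lie below those of the sphere.

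The reason why the theorem holds nevertheless is as follows. Write the eigenvalues as $\alpha(\alpha+n-1)$. On the sphere, the numbers $\alpha$ are the nonnegative integers. Under a small smooth perturbation they move by amounts $x$ which are distributed like averages of the perturbation over great circles, as in Weinstein's theory of eigenvalue clusters \cite{We,CdV}. The threshold $\alpha\le q$ lies exactly at a cluster. Consequently the count drops by the size of a cluster times the mean of $\lceil x\rceil$. This is at least the mean of $x$, which is determined by the loss of volume. No sign condition on $x$ is needed.

To apply this to $\Sigma$, we map it to the sphere by its first $n+1$ eigenfunctions, as in the pinching theorems of Petersen and Aubry \cite{Pe,Au}. The Bochner inequality shows that the resulting perturbation, divided by $\eps$, is compact in $L^p$ for some $p>1$. A counting argument of Birman--Schwinger type then shows that this weak control is enough.

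\medskip

Section \ref{s:pre} lists the known results that we use. In Section \ref{s:round} we transfer the eigenvalue problem from an almost round space to the sphere. Section \ref{s:eig} contains the proof of Theorem \ref{t:spec}. Theorem \ref{t:main} and Corollary \ref{c:yau} are proved in Section \ref{s:poly}.

\section{Preliminaries}\label{s:pre}

All measures on $RCD$ spaces have full support, and $P_t$ denotes the heat flow. We use freely the Bishop--Gromov inequality, the local Poincar\'e inequality, the Cheng--Yau estimate, and the mean value inequality
\begin{equation}\label{mvi}
u(x)^2\le C(N)\fint_{B_r(x)}u^2\,dm
\end{equation}
for harmonic functions on $RCD(0,N)$ spaces; see \cite{HKX}. If $f$ is a finite linear combination of eigenfunctions on an $RCD(n-1,n)$ space, then $f$ is Lipschitz, $|\nabla f|^2\in W^{1,2}$ has a measure valued Laplacian, and the Bochner inequality
\begin{equation}\label{bochner}
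\tfrac12\Delta|\nabla f|^2\ge\tfrac1n(\Delta f)^2+\langle\nabla f,\nabla\Delta f\rangle+(n-1)|\nabla f|^2
\end{equation}
holds in the sense of measures \cite{EKS,Sa,HKX}.

\begin{thm}[Volume, \cite{DPG18,BGHZ}]\label{t:vol}
Let $Y$ be an $RCD(K,n)$ space, where $n$ is an integer.
\begin{enumerate}[(a)]
\item Either $\Hm^n(Y)=0$, or $m$ is a constant multiple of $\Hm^n$. In the second case $Y$ is called noncollapsed, and the $\Hm^n$-measure of a ball is at most that of the corresponding ball in the model space.
\item The $\Hm^n$-measure of closed balls is continuous under pointed Gromov--Hausdorff convergence of $RCD(K,n)$ spaces.
\item An $RCD(0,n)$ space with $\theta=1$ is $\R^n$. An $RCD(n-1,n)$ space with $\theta=1$ is $\Sp$.
\end{enumerate}
\end{thm}

If $\Hm^n(Y)=0$, the usual density theorem for Hausdorff measures gives
\begin{equation}\label{density}
\lim_{r\to0}\frac{r^n}{m(B_r(x))}=0\qquad\text{for $m$-a.e. }x.
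\end{equation}
A noncollapsed space is $n$-rectifiable, and its tangent module is $n$-dimensional and agrees with the bundle of approximate tangent spaces \cite{MN,GP}. In particular, the area formula \cite{AK} holds for Lipschitz maps to $\Sp$, with the Jacobian computed from the Gram matrix of the gradients.

\begin{thm}[Stability]\label{t:stab}
Normalized pointed $RCD(K,n)$ spaces form a compact class for measured Gromov--Hausdorff convergence. Let $Y_i\to Y$ in this class.
\begin{enumerate}[(a)]
\item If the diameters are bounded, the eigenvalues converge, and normalized eigenfunctions converge uniformly along a subsequence \cite{GMS}.
\item Let $u_i$ be functions on balls of $Y_i$ that are locally uniformly bounded and locally uniformly Lipschitz, with $\|\Delta u_i\|_\infty\to0$. Then a subsequence converges, locally uniformly and locally strongly in $W^{1,2}$, to a harmonic function \cite{AH}.
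\item If the $Y_i$ are noncollapsed and $Y=\Sp$, then for large $i$ there are homeomorphisms $Y_i\to\Sp$ that are uniformly close to the given approximation maps \cite{CC1,KM}.
\end{enumerate}
\end{thm}

\begin{thm}[Heat kernel]\label{t:heat}
Let $Y$ be a compact $RCD(0,n)$ space with heat kernel $p_t$, and let $Z(t)=\int p_t(x,x)\,dm$.
\begin{enumerate}[(a)]
\item $p_t(x,y)\le C(n)/m(B_{\sqrt t}(x))$ \cite{JLZ}, and $\Lip(P_tf)\le t^{-1/2}\|f\|_\infty$ \cite{AGS}.
\item $t^{n/2}Z(t)$ is nondecreasing, by the Li--Yau inequality \cite{GM}.
\item $(4\pi t)^{n/2}Z(t)\to\Hm^n(Y)$ as $t\to0$.
\end{enumerate}
\end{thm}

For noncollapsed $Y$, part (c) is Weyl's law \cite{AHT,ZZ}. Otherwise it follows from (a) and \eqref{density} by dominated convergence.

\medskip

Next we recall some analysis on the round sphere $(\Sp,g)$. Integrals over $\Sp$ are taken with respect to $\vol$ unless another measure is shown. Let $\cY_j$ be the space of spherical harmonics of degree $j$. Put $M_j=\dim\cY_j$ and $\cP_D=\bigoplus_{j\le D}\cY_j$. Thus $\cP_D$ consists of the restrictions of polynomials of degree at most $D$. We write
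\[
\cN_q=\dim\cP_q=\cN_{\Sp}(q(q+n-1))=\dim H^q(\R^{n+1}).
\]
As $q\to\infty$,
\begin{equation}\label{mult}
M_q\sim\frac{2q^{n-1}}{(n-1)!},\qquad \cN_q\sim\frac{qM_q}{n}.
\end{equation}
For $v\in\cP_D$, $k\in\{1,2\}$ and $s\in\{2,\infty\}$ we have
\begin{equation}\label{bernstein}
\|\nabla^kv\|_s\le CD^k\|v\|_s,\qquad\|v\|_\infty^2\le CD^n\|v\|_2^2 .
\end{equation}
There is also a linear operator $T_D:L^2\to\cP_{2D}$, the de la Vall\'ee Poussin operator, which is the identity on $\cP_D$ and is bounded on $L^2$ and on $L^\infty$ uniformly in $D$. See \cite{DX} for these facts.

\begin{thm}[Spectral cluster bound, \cite{Ho,Sm}]\label{t:cluster}
Let $a$ be a symmetric two-tensor and $b$ a function on $\Sp$, both in a sufficiently small $C^\infty$ neighborhood of zero. Let $L$ be the operator of the form $\int(g+a)(\nabla v,\nabla v)$ on $L^2((1+b)\vol)$. If $v$ is a combination of eigenfunctions of $\sqrt L$ with eigenvalues in $[s,s+1]$, then
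\[
\|v\|_\infty^2\le C(n)(1+s)^{n-1}\|v\|_2^2.
\]
\end{thm}

Put $c_n=(n-1)/2$ and $A=(-\Delta+c_n^2)^{1/2}$, so that $A=j+c_n$ on $\cY_j$. We write $\Pp$ and $\E$ for probability and expectation with respect to the normalized Liouville measure on the unit tangent bundle of $\Sp$.

\begin{thm}[Averaging, \cite{We,CdV}]\label{t:weinstein}
Let $B$ be a classical pseudodifferential operator on $\Sp$. Then $B(t)=e^{itA}Be^{-itA}$ is a smooth $2\pi$-periodic family of such operators of the same order. Its average $\bar B$ commutes with $A$, and the principal symbol of $\bar B$ is the average of that of $B$ along the geodesic flow.

If $Q$ is self-adjoint, has order zero and commutes with $A$, then the normalized counting measure of the eigenvalues of $Q|_{\cY_j}$ converges weakly, as $j\to\infty$, to the distribution of the principal symbol of $Q$ under $\Pp$.
\end{thm}

\section{Almost round spaces}\label{s:round}

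In this section $\Sigma_i$ is a sequence of noncollapsed $RCD(n-1,n)$ spaces, $n\ge2$, with measure $\Hm^n$. We assume that $\Sigma_i\to\Sp$ and that no $\Sigma_i$ is isometric to $\Sp$. We also fix integers $q_i\to\infty$. We mostly omit the index $i$, and we pass to subsequences without comment. All statements are meant for large $i$. The constants $C$, $c$, and those implied by $O(\cdot)$, depend only on $n$ unless we say otherwise. Note that
\begin{equation}\label{ahlfors}
cr^n\le\Hm^n(B_r(x))\le Cr^n\qquad(x\in\Sigma,\ 0<r\le\pi).
\end{equation}

Let $f_1,\dots,f_{n+1}$ be the first nonconstant eigenfunctions, with
\[
-\Delta f_j=\lambda_jf_j,\qquad\fint f_jf_k=\frac{\delta_{jk}}{n+1}.
\]
By \eqref{bochner} we have $\lambda_j\ge n$, and by Theorem \ref{t:stab} we have $\lambda_j\to n$. Define
\[
\eps=\frac1{n+1}\sum_j(\lambda_j-n),\qquad \lambda=q(q+n-1),\qquad\tau=\eps q .
\]
Then $\eps\to0$, and $\eps>0$ by the Obata theorem of \cite{Ke2}. We assume nothing about the size of $\tau$. We also fix the exponents
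\[
p=1+\frac1{2n},\qquad p_0=1+\frac1n .
\]

The maps $F=(f_1,\dots,f_{n+1})$ are uniformly Lipschitz by Theorem \ref{t:heat}(a). They converge uniformly to an isometry from $\Sp$ onto the unit sphere of $\R^{n+1}$. Hence $|F|\to1$ uniformly, and
\[
\Phi=F/|F|:\Sigma\to\Sp
\]
is uniformly Lipschitz. By Theorem \ref{t:stab}(c), $\Phi$ is homotopic to a homeomorphism, so it is surjective. We measure the deviation of $\Sigma$ from the sphere by the bounded symmetric matrix
\[
G_{jk}=\langle\nabla f_j,\nabla f_k\rangle+f_jf_k-\delta_{jk}.
\]
The first lemma shows that $G$ has size $\eps$, rather than $\sqrt\eps$.

\begin{lem}\label{l:G}
We have $\|G\|_{p_0}\le C\eps$. For $0<t\le1$,
\[
\|G-P_tG\|_1\le C\eps t,\qquad \|P_tG\|_\infty+\Lip(P_tG)\le C(n,t)\eps .
\]
\end{lem}

\begin{proof}
Let $\xi\in\R^{n+1}$ be a unit vector and $f=\xi\cdot F$. Then $\Delta f=-nf+h$ with $|h|+|\nabla h|\le C\eps$. Since $G(\xi,\xi)=|\nabla f|^2+f^2-1$, the Bochner inequality gives
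\[
\tfrac12\Delta G(\xi,\xi)\ge\tfrac1n(\Delta f)^2+f\Delta f+\langle\nabla f,\nabla h\rangle
=\tfrac1nh\Delta f+\langle\nabla f,\nabla h\rangle\ge-C\eps .
\]
The measure $\Delta G(\xi,\xi)$ has total mass zero, so its total variation is at most $C\eps$. By polarization the same holds for every entry of $\Delta G$. The identity $P_tG-G=\int_0^tP_s(\Delta G)\,ds$ now gives the $L^1$ estimate.

By Theorem \ref{t:heat}(a), \eqref{ahlfors} and interpolation,
\[
\|P_s(\Delta G)\|_{p_0}\le C\eps s^{-n/(2n+2)}\qquad(s\le1).
\]
For $s\ge1$ this norm is at most $C\eps e^{-ns}$, by the spectral gap. Integrating over $s\in(0,\infty)$ gives $\|G-\fint G\|_{p_0}\le C\eps$. Also
\[
\fint G_{jk}=\delta_{jk}\frac{\lambda_j-n}{n+1}=O(\eps).
\]
This proves the first claim. The last one follows from it and Theorem \ref{t:heat}(a).
\end{proof}

Since $G$ is bounded and $p<p_0\le2$, we obtain in particular
\begin{equation}\label{G2}
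\int|G|^2\le C\eps^p .
\end{equation}
The next lemma is the maximal function argument of Cheeger and Colding \cite{CC3}. Let $\Omega$ be the compact set of those $x\in\Sigma$ for which
\[
\fint_{B_r(x)}|G|\le\eps^{1/(2n+2)}\qquad\text{for all }r>0 .
\]
Then $|G|\le\eps^{1/(2n+2)}$ almost everywhere on $\Omega$.

\begin{lem}\label{l:good}
We have $\Hm^n(\Sigma\setminus\Omega)+\vol(\Sp\setminus\Phi(\Omega))\le C\eps^p$, and
\begin{equation}\label{colip}
d(\Phi(x),\Phi(y))\ge\tfrac12d(x,y)\qquad\text{for all }x\in\Omega,\ y\in\Sigma .
\end{equation}
\end{lem}

\begin{proof}
The maximal inequality in $L^{p_0}$ gives
\[
\Hm^n(\Sigma\setminus\Omega)\le C\big(\eps^{1-1/(2n+2)}\big)^{p_0}=C\eps^p.
\]
The bound for $\Sp\setminus\Phi(\Omega)$ follows because $\Phi$ is surjective and Lipschitz.

Suppose that \eqref{colip} fails for infinitely many $i$, at points $x,y$ with $r=d(x,y)$. Then $r\to0$, since $\Phi$ converges to an isometry. By Bishop--Gromov and Theorem \ref{t:vol}, the rescaled spaces $(\Sigma,d/r,x)$ converge to $(\R^n,0)$, and $y$ converges to a unit vector $y_\infty$. The maps $(F-F(x))/r$ are uniformly Lipschitz on the rescaled spaces, and their Laplacians are $O(r)$. By Theorem \ref{t:stab}(b) they converge to a Lipschitz harmonic map vanishing at $0$, that is, to a linear map $T:\R^n\to\R^{n+1}$.

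The Gram matrix of their gradients is $I+G-F\otimes F$. Since $x\in\Omega$, it converges in $L^1_{\rm loc}$ to $I-z\otimes z$, where $z=\lim F(x)$ is a unit vector. Thus $TT^*=I-z\otimes z$, and $T$ is an isometry onto $z^\perp$. It follows that $(\Phi(y)-\Phi(x))/r\to Ty_\infty$, which has length one. This is a contradiction.
\end{proof}

For a smooth function $v$ on $\Sp$ we set
\begin{gather*}
e(v)=\lambda v^2+|\nabla v|^2+\lambda^{-1}|\nabla^2v|^2,\\
Rv=\Delta(v\circ\Phi)-(\Delta v)\circ\Phi .
\end{gather*}
For $u\in W^{1,2}(\Sigma)$ we set $\mathcal Q(u)=\int_\Sigma(|\nabla u|^2-\lambda u^2)$.

\begin{prop}[First order expansion]\label{p:exp}
There are symmetric two-tensors $a_i$, functions $b_i$ and nonnegative measures $\nu_i$ on $\Sp$ with the following properties.
\begin{enumerate}[(a)]
\item $\|a_i\|_p+\|b_i\|_p\le C$, and a subsequence of $(a_i,b_i)$ converges in $L^p$. Moreover $\fint(\frac1n\tr a_i-b_i)\to\frac1n$ and $\nu_i(\Sp)\le C\eps^p$.
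\item For every smooth $v$,
\begin{multline*}
\mathcal Q(v\circ\Phi)-\lambda^{-1}\|Rv\|_2^2\\
\ge\int\big[(g+\eps a_i)(\nabla v,\nabla v)-\lambda(1+\eps b_i)v^2\big]-\int e(v)\,d\nu_i .
\end{multline*}
\end{enumerate}
In addition,
\begin{equation}\label{volume}
1-\theta(\Sigma)=\tfrac12\eps+O(\eps^p).
\end{equation}
\end{prop}

\begin{proof}
The matrix $I+G-F\otimes F$ is the Gram matrix of $n+1$ vectors in an $n$-dimensional space, so it is singular almost everywhere. Where $|G|\le\frac12$, this means that $F\cdot(I+G)^{-1}F=1$. Hence
\begin{equation}\label{F2}
|F|^2=1+G(\Phi,\Phi)+O(|G|^2).
\end{equation}
Where $|G|>\frac12$, \eqref{F2} holds trivially.

Let $\Pi=I-\Phi\otimes\Phi$ be the projection onto $T_\Phi\Sp$. The Gram matrix of the gradients of the components of $\Phi$ is
\[
\Gamma=|F|^{-2}\Pi(I+G)\Pi=\Pi+\Gamma_1+O(|G|^2),\qquad\Gamma_1=\Pi G\Pi-G(\Phi,\Phi)\Pi .
\]
We regard $\Gamma$ and $\Gamma_1$ as bilinear forms on $T_\Phi\Sp$. Then $|\nabla(v\circ\Phi)|^2=\Gamma(\nabla v,\nabla v)$, and the Jacobian of $\Phi$ is
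\[
J=\sqrt{\det\Gamma}=1+\tfrac12\tr\Gamma_1+O(|G|^2).
\]
We have $\tr\Gamma_1=\tr G-(n+1)G(\Phi,\Phi)$, $\fint\tr G=\eps$ and $\fint|F|^2=1$. So \eqref{F2} and \eqref{G2} give
\begin{equation}\label{meantrace}
\fint_\Sigma\tr\Gamma_1=\eps+O(\eps^p).
\end{equation}

By \eqref{colip}, $\Phi$ is injective on $\Omega$. The area formula shows that it pushes $J\,\Hm^n|_\Omega$ forward to $\vol|_{\Phi(\Omega)}$, and $J\to1$ uniformly on $\Omega$. Together with Lemma \ref{l:good}, this yields
\[
\vol(\Sp)=\int_\Omega J+O(\eps^p)=(1+\tfrac12\eps)\Hm^n(\Sigma)+O(\eps^p),
\]
which is \eqref{volume}.

On $\Phi(\Omega)$ define
\[
\eps a_i=\big(\Gamma_1-\tfrac12(\tr\Gamma_1)g\big)\circ\Phi^{-1},\qquad
\eps b_i=-\tfrac12(\tr\Gamma_1)\circ\Phi^{-1},
\]
where $\Phi^{-1}$ is the inverse of $\Phi|_\Omega$. Put $a_i=0$ and $b_i=0$ elsewhere. Then $\frac1n\tr a_i-b_i=(n\eps)^{-1}(\tr\Gamma_1)\circ\Phi^{-1}$ on $\Phi(\Omega)$. Its mean over $\Sp$ tends to $1/n$, by \eqref{meantrace}, \eqref{G2} and Lemma \ref{l:good}.

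The pair $(a_i,b_i)$ depends linearly, with fixed smooth coefficients, on the matrix $\widehat G=\eps^{-1}G\circ\Phi^{-1}$, extended by zero. By Lemma \ref{l:G}, $\|\widehat G\|_{p_0}\le C$. Fix $t\in(0,1]$. By Lemma \ref{l:G} and \eqref{colip}, the matrices $\eps^{-1}(P_tG)\circ\Phi^{-1}$ are uniformly bounded and uniformly Lipschitz on $\Phi(\Omega)$. Extend them to $\Sp$ with uniform bounds of the same kind. The extensions differ from $\widehat G$ by at most $Ct+C(n,t)\eps^p$ in $L^1$. By Arzel\`a--Ascoli, the sequence $\widehat G$ is therefore precompact in $L^1$. Since it is bounded in $L^{p_0}$, it is precompact in $L^p$.

Define
\[
\nu_i=C_0\Big(\Phi_*\big((|G|^2+\eps^2+1_{\Sigma\setminus\Omega})\Hm^n\big)+1_{\Sp\setminus\Phi(\Omega)}\vol\Big),
\]
where $C_0=C_0(n)$ is large. Its mass is $O(\eps^p)$. This proves (a).

For (b), change variables in the part of $\mathcal Q(v\circ\Phi)$ that lies over $\Omega$. On $\Omega$ we have
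\[
\Gamma/J=(g+\eps a_i)\circ\Phi+O(|G|^2),\qquad 1/J=(1+\eps b_i)\circ\Phi+O(|G|^2).
\]
The resulting errors, and the integrals over $\Sigma\setminus\Omega$ and $\Sp\setminus\Phi(\Omega)$, add up to at most $\frac12\int e(v)\,d\nu_i$.

It remains to estimate $Rv$. Let $\tilde v(z)=v(z/|z|)$. Then $D\tilde v(z)\cdot z=0$, $D^2\tilde v(z)(z,z)=0$, and $\Delta_{\R^{n+1}}\tilde v(z)=|z|^{-2}(\Delta v)(z/|z|)$. The chain rule applied to $v\circ\Phi=\tilde v\circ F$ gives
\[
\Delta(v\circ\Phi)=|F|^{-2}(\Delta v)\circ\Phi+\sum_{j,k}G_{jk}\,\partial_j\partial_k\tilde v(F)-\sum_j(\lambda_j-n)f_j\,\partial_j\tilde v(F).
\]
By \eqref{F2},
\[
|Rv|\le C(|G|+\eps)\,(|\nabla^2v|+|\nabla v|)\circ\Phi.
\]
Hence $\lambda^{-1}\|Rv\|_2^2\le\frac12\int e(v)\,d\nu_i$, and (b) follows.
\end{proof}

We next show that pullbacks of polynomials account for all low frequencies on $\Sigma$, apart from a space of small dimension.

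\begin{lem}\label{l:jackson}
There are an integer $D$ with $q\le D\le Cq$, and at most $C\eps^pq^n$ linear functionals on $W^{1,2}(\Sigma)$, with the following property. If $w$ is annihilated by these functionals and is orthogonal in $L^2(\Sigma)$ to $\{v\circ\Phi:v\in\cP_D\}$, then
\[
\|\nabla w\|_2^2\ge3\lambda\|w\|_2^2.
\]
\end{lem}

\begin{proof}
Let $\ell=kq$, where the integer $k=k(n)$ will be chosen below. Put $r=1/\ell$ and $D=(n+2)\ell$. Consider the Jackson kernel
\[
K(y,y')=\ell^n\left(\frac{\sin(\ell\vartheta/2)}{\ell\sin(\vartheta/2)}\right)^{2n+4},\qquad\vartheta=d(y,y').
\]
It is a polynomial of degree at most $D$ in $\cos\vartheta=y\cdot y'$, so $K(y,\cdot)\in\cP_D$. It satisfies
\[
0\le K\le Cr^{-n}(1+\vartheta/r)^{-2n-4},\qquad K\ge cr^{-n}\ \text{ if }\vartheta\le r.
\]

Let $U$ be the $2r$-neighborhood of $\Omega$. For $x\in U$ and $x'\in\Sigma$ put $K_x(x')=K(\Phi(x),\Phi(x'))$. By \eqref{colip},
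\[
d(\Phi(x),\Phi(x'))\ge\tfrac12d(x,x')-Cr,
\]
so $K_x(x')\le Cr^{-n}(1+d(x,x')/r)^{-2n-4}$. Also $\int K_x\ge c$, by \eqref{ahlfors} and the Lipschitz bound for $\Phi$. The orthogonality assumption gives $\int wK_x=0$. Jensen's inequality therefore yields
\[
w(x)^2\le Cr^{-n}\int_\Sigma\frac{|w(x)-w(x')|^2}{(1+d(x,x')/r)^{2n+4}}\,d\Hm^n(x')\qquad\text{for a.e. }x\in U.
\]
The Poincar\'e inequality and a covering argument give
\[
\iint_{d(x,x')\le\rho}|w(x)-w(x')|^2\le C\rho^{n+2}\|\nabla w\|_2^2\qquad(\rho>0).
\]
Summing over $\rho=2^jr$, $j\ge0$, we obtain $\int_Uw^2\le Cr^2\|\nabla w\|_2^2$.

Now cover $\Sigma$ by balls $B$ of radius $r$ centered at the points of a maximal $r$-separated set. The balls that meet $\Omega$ lie in $U$. By Lemma \ref{l:good}, at most $C\eps^pr^{-n}$ of the balls do not meet $\Omega$. For each of these we impose the condition $\int_Bw=0$, so that $\int_Bw^2\le Cr^2\int_{2B}|\nabla w|^2$. Altogether
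\[
\|w\|_2^2\le C_1r^2\|\nabla w\|_2^2,
\]
where $C_1$ does not depend on $k$. Since $\lambda\le nq^2$, it suffices to take $k^2\ge3nC_1$.
\end{proof}

\begin{prop}[Transfer to the sphere]\label{p:transfer}
There is a subspace $\mathcal W\subset\cP_D$ with $\dim\mathcal W\ge\cN_\Sigma(\lambda)-C\eps^pq^n$ such that every $v\in\mathcal W$ satisfies
\[
\int\big[(g+\eps a_i)(\nabla v,\nabla v)-\lambda(1+\eps b_i)v^2\big]\le\int e(v)\,d\nu_i .
\]
\end{prop}

\begin{proof}
Let $u$ lie in the span of the eigenfunctions of $\Sigma$ with eigenvalue at most $\lambda$, so that $\mathcal Q(u)\le0$. Write $u=v\circ\Phi+w$, where $v\in\cP_D$ and $w$ is orthogonal to all pullbacks of elements of $\cP_D$. Since $\Phi$ is surjective, $v$ and $w$ are uniquely determined, and they depend linearly on $u$. We restrict to those $u$ for which $w$ satisfies the linear conditions of Lemma \ref{l:jackson}. This lowers the dimension by at most $C\eps^pq^n$.

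Because $\Delta v\in\cP_D$, we have
\[
\int\langle\nabla(v\circ\Phi),\nabla w\rangle=-\int w\,Rv.
\]
Hence
\begin{align*}
0\ge\mathcal Q(u)&\ge\mathcal Q(v\circ\Phi)-2\|Rv\|_2\|w\|_2+2\lambda\|w\|_2^2\\
&\ge\mathcal Q(v\circ\Phi)-\lambda^{-1}\|Rv\|_2^2+\lambda\|w\|_2^2 .
\end{align*}
If $v=0$, this forces $w=0$. Thus $u\mapsto v$ is injective. Its image has the required property by Proposition \ref{p:exp}(b).
\end{proof}

\section{Eigenvalue comparison}\label{s:eig}

In the next two lemmas we keep the setting of Section \ref{s:round}. Fix a \emph{smooth} symmetric two-tensor $a$ and a \emph{smooth} function $b$ on $\Sp$, and a number $\delta\in(0,1)$. All three are independent of $i$. The symbol $o(1)$ refers to the limit $i\to\infty$ with these data fixed.

Let $L_\eps$ be the operator of the form $\int(g+\eps a)(\nabla v,\nabla v)$ on $L^2((1+\eps b)\vol)$. Let $\cN'$ be the number of its eigenvalues in $[0,(1+\delta\eps)\lambda]$. On the unit tangent bundle put
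\[
\sigma(y,\xi)=a(\xi,\xi)-b(y),
\]
and let $\bar\sigma$ be the average of $\sigma$ along the geodesic flow.

\begin{lem}[Smooth perturbations]\label{l:smooth}
We have
\[
\cN_q-\cN'\ge M_q\Big(\E\big\lceil\tfrac\tau2(\bar\sigma-3\delta)\big\rceil-o(1)(1+\tau)\Big).
\]
\end{lem}

\begin{proof}
In this proof the constants may depend on $a$ and $b$, and functions are complex valued. The substitution $v=(1+\eps b)^{-1/2}z$ shows that $L_\eps+c_n^2$ is unitarily equivalent to an operator on $L^2(\vol)$ with quadratic form
\[
\langle(A^2+\eps Y)z,z\rangle+O(\eps^2)\|Az\|_2^2 .
\]
Here $Y$ is a symmetric differential operator of order two, whose principal symbol equals $\sigma$ on unit vectors.

We perform one step of Weinstein's averaging. In the notation of Theorem \ref{t:weinstein}, put
\[
B=\tfrac12A^{-1/2}(Y-\bar Y)A^{-1/2},\qquad S=\frac1{2\pi}\int_0^{2\pi}tB(t)\,dt .
\]
These are symmetric pseudodifferential operators of order one, and $\bar B=0$. Integration by parts in $t$ gives $i[A,S]=B$. Therefore
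\[
i[A^2,S]=AB+BA=Y-\bar Y+Y_1,
\]
where $Y_1$ has order at most one.

The unitary group $e^{itS}$ is bounded on each Sobolev space, uniformly for $|t|\le1$, and taking a commutator with $S$ does not raise the order. Apply Taylor's formula in $t$ to $e^{itS}(A^2+\eps Y)e^{-itS}$, and put $t=\eps$. We find that $L_\eps+c_n^2$ is unitarily equivalent to an operator that is bounded below, in the sense of forms, by
\begin{equation}\label{normal}
A^2+\eps\bar Y-C(\eps A+\eps^2A^2).
\end{equation}

Let $s_{j,1},\dots,s_{j,M_j}$ be the eigenvalues of $A^{-1}\bar YA^{-1}$ on $\cY_j$. They are uniformly bounded. The eigenvalues of \eqref{normal} are
\[
(j+c_n)^2\Big(1+\eps s_{j,k}-\frac{C\eps}{j+c_n}-C\eps^2\Big).
\]
Recall that $\lambda+c_n^2=(q+c_n)^2$. Suppose that one of these eigenvalues is at most $(1+\delta\eps)(q+c_n)^2$. If $j\ge q/2$, taking square roots gives
\[
j+c_n\le(q+c_n)\big(1+\tfrac\eps2(\delta-s_{j,k}+o(1))\big),
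\]
and hence
\begin{equation}\label{counted}
j-q\le-x_{j,k},\qquad\text{where }x_{j,k}=\tfrac\tau2(s_{j,k}-2\delta).
\end{equation}
If $j<q/2$, then \eqref{counted} holds automatically, since $\tau=o(q)$. By the min-max principle, $\cN'$ is at most the number of pairs $(j,k)$ satisfying \eqref{counted}. Thus
\begin{equation}\label{twosums}
\cN_q-\cN'\ge\sum_{0\le l\le q}\#\{k:x_{q-l,k}>l\}-\sum_{l\ge1}\#\{k:x_{q+l,k}\le-l\}.
\end{equation}

Only terms with $l\le C\tau$ occur. For these, $M_{q\pm l}/M_q\to1$ uniformly. By Theorem \ref{t:weinstein},
\[
M_j^{-1}\#\{k:s_{j,k}>t\}\ge\Pp(\bar\sigma>t+\delta)-o(1),
\]
uniformly for $t\in\R$ and $j\ge q/2$. Put $x=\frac\tau2(\bar\sigma-3\delta)$. The right side of \eqref{twosums} is then at least
\[
M_q\Big(\sum_{l\ge0}\Pp(x>l)-\sum_{l\ge1}\Pp(x\le-l)-o(1)(1+\tau)\Big).
\]
The difference of the two sums is $\E\lceil x\rceil$.
\end{proof}

\begin{lem}[Rough perturbations]\label{l:rough}
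Suppose that $\|a_i-a\|_p+\|b_i-b\|_p\le\kappa$ for large $i$. Then
\[
\cN_\Sigma(\lambda)\le\cN'+\big(C(\kappa/\delta)^p+o(1)\big)(1+\tau)M_q ,
\]
where $C$ depends only on $n$.
\end{lem}

\begin{proof}
Let $\|\cdot\|$ be the norm of $L^2((1+\eps b)\vol)$. For large $i$ it is within a factor of two of $\|\cdot\|_2$. Put $V=|a_i-a|+|b_i-b|$ and $\tilde e(v)=e(T_Dv)$. Define two nonnegative quadratic forms of finite rank on $L^2$ by
\[
\mathcal B_1(v)=\eps\int V\tilde e(v),\qquad\mathcal B_2(v)=\int\tilde e(v)\,d\nu_i ,
\]
and let $\mathcal B=\mathcal B_1+\mathcal B_2$. Since $T_D$ is the identity on $\cP_D$, Proposition \ref{p:transfer} gives
\begin{equation}\label{onW}
\langle(L_\eps-\lambda)v,v\rangle\le\mathcal B(v)\qquad(v\in\mathcal W).
\end{equation}

Put $g_s=2^s\delta\eps\lambda$, and let $s_*$ be the least integer with $g_{s_*}\ge\lambda$. For $0\le s<s_*$, let $W_s$ be the spectral subspace of $L_\eps-\lambda$ for the interval $(g_s,g_{s+1}]$. Let $W_{s_*}$ be the spectral subspace for $(g_{s_*},\infty)$. The sum of these spaces has codimension $\cN'$.

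We claim that every finite orthonormal system $(v_k)$ in $W_s$ satisfies
\begin{equation}\label{window}
\sum_k\tilde e(v_k)(y)\le C\lambda q^{n-1}(1+2^s\tau)\qquad(y\in\Sp).
\end{equation}
The form $v\mapsto\tilde e(v)(y)$ has rank at most $C(n)$. So it is enough to prove the bound for a single unit vector $v$. By \eqref{bernstein}, $\tilde e(v)\le C\lambda\|T_Dv\|_\infty^2$.

If $s<s_*$, the spectrum of $\sqrt{L_\eps}$ on $W_s$ lies in a subinterval of $[0,Cq]$ of length at most $C2^s\tau$. Since $(\eps a,\eps b)\to0$ in $C^\infty$, Theorem \ref{t:cluster} applies for large $i$. With the Cauchy--Schwarz inequality it gives
\[
\|T_Dv\|_\infty^2\le C\|v\|_\infty^2\le Cq^{n-1}(1+2^s\tau).
\]
If $s=s_*$, then $\|T_Dv\|_\infty^2\le Cq^n$ by \eqref{bernstein}, and $2^{s_*}\tau\ge q$. This proves \eqref{window}. By \eqref{bernstein} we also have $\int\tilde e(v)\le C\lambda\|v\|^2$.

Put $t_s=g_s/(4(s+1)^2)$. For $l=1,2$, diagonalize $\mathcal B_l$ on $W_s$, and let $n_{l,s}$ be the number of its eigenvalues larger than $t_s$. For a unit vector $v$, H\"older's inequality gives
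\[
\mathcal B_1(v)^p\le C\eps^p\lambda^{p-1}\int V^p\tilde e(v).
\]
Summing over the eigenvectors and using \eqref{window}, we get
\[
n_{1,s}\le C(\kappa/\delta)^p(s+1)^{2p}2^{-sp}(1+2^s\tau)q^{n-1}.
\]
In the same way, using $\nu_i(\Sp)\le C\eps^p$,
\[
n_{2,s}\le C\delta^{-1}\eps^{p-1}(s+1)^22^{-s}(1+2^s\tau)q^{n-1}.
\]
Since $p>1$ and $s_*\le C\log(2/(\delta\eps))$, it follows that
\begin{equation}\label{removed}
\sum_{s=0}^{s_*}(n_{1,s}+n_{2,s})\le\big(C(\kappa/\delta)^p+o(1)\big)(1+\tau)q^{n-1}.
\end{equation}

Let $W_s'$ be the orthogonal complement in $W_s$ of all the eigenvectors just counted. On $W_s'$ we have $\mathcal B\le2t_s\|\cdot\|^2$. Suppose that $v=\sum_sv_s$ is a nonzero element of $\mathcal W$ with $v_s\in W'_s$. Then
\begin{align*}
\mathcal B(v)&\le\Big(\sum_s\mathcal B(v_s)^{1/2}\Big)^2\le2\sum_s(s+1)^2\mathcal B(v_s)\\
&\le\sum_sg_s\|v_s\|^2<\langle(L_\eps-\lambda)v,v\rangle .
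\end{align*}
This contradicts \eqref{onW}. Hence $\dim\mathcal W$ is at most the codimension of $\bigoplus_sW_s'$, which is at most $\cN'$ plus the sum in \eqref{removed}. The lemma now follows from Proposition \ref{p:transfer} and \eqref{mult}, because $\eps^pq^n=o(1)\tau q^{n-1}$.
\end{proof}

Away from the sphere we only need the following uniform version of Weyl's law.

\begin{lem}\label{l:weyl}
Let $\Sigma_i$ be any $RCD(n-1,n)$ spaces with $\theta(\Sigma_i)\to\theta$, and let $q_i\to\infty$ be integers. Then
\[
\cN_{\Sigma_i}\big(q_i(q_i+n-1)\big)/\cN_{q_i}\to\theta.
\]
\end{lem}

\begin{proof}
We may assume that $\Sigma_i\to\Sigma_\infty$. By Theorem \ref{t:vol}(b), $\theta(\Sigma_\infty)=\theta$. Let $z_i(t)=(4\pi t)^{n/2}Z_i(t)$, where $Z_i$ is the heat trace of $\Sigma_i$. For fixed $t$ we have $z_i(t)\to z_\infty(t)$. Indeed, the eigenvalues converge, and the tails of the series are uniformly small because $Z_i(t/2)$ is bounded, by Theorem \ref{t:heat}(a).

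If $t_i\to0$, parts (b) and (c) of Theorem \ref{t:heat} give
\[
\Hm^n(\Sigma_i)\le z_i(t_i)\le z_i(t)
\]
for fixed $t$ and large $i$. Letting $i\to\infty$ and then $t\to0$, we obtain $z_i(t_i)\to\theta\vol(\Sp)$.

Put $\Lambda_i=q_i(q_i+n-1)$, and apply this with $t_i=s/\Lambda_i$ for each $s>0$. The continuity theorem for Laplace transforms gives
\[
\Lambda_i^{-n/2}\cN_{\Sigma_i}(\Lambda_i)\to\frac{\theta\vol(\Sp)}{(4\pi)^{n/2}\Gamma(\frac n2+1)}.
\]
The same formula holds for the sphere with $\theta=1$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:spec}]
Suppose that the theorem is false. Then there are spaces $\Sigma_i$ and integers $q_i\to\infty$ such that, with $\theta_i=\theta(\Sigma_i)$ and $\lambda=q_i(q_i+n-1)$,
\begin{equation}\label{contra}
\cN_{q_i}-\cN_{\Sigma_i}(\lambda)<(1-\gamma)(1-\theta_i)\cN_{q_i}.
\end{equation}
No $\Sigma_i$ is the round sphere. By Lemma \ref{l:weyl}, every limit point $\theta$ of the $\theta_i$ satisfies $1-\theta\le(1-\gamma)(1-\theta)$. Hence $\theta_i\to1$. By Theorem \ref{t:vol}, the $\Sigma_i$ are noncollapsed for large $i$ and converge to $\Sp$. We are therefore in the setting of Section \ref{s:round}.

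Let $0<\kappa\le\delta$ be small numbers, to be fixed below. By Proposition \ref{p:exp}(a) we can choose smooth $a,b$ such that $\|a_i-a\|_p+\|b_i-b\|_p\le\kappa$ for all large $i$ in a subsequence. Put $\zeta=\bar\sigma-3\delta$. The Liouville measure is invariant under the geodesic flow, so $\E\bar\sigma=\fint(\frac1n\tr a-b)$ and $\|\bar\sigma\|_p\le\|\sigma\|_p$. Hence
\[
\E\zeta\ge\frac1n-C\delta,\qquad\big(\E|\zeta|^p\big)^{1/p}\le C_1,
\]
where $C_1=C_1(n)$. For small $\delta$, H\"older's inequality then gives $\Pp(\zeta>0)\ge c_1$, where $c_1=c_1(n)>0$.

We use the two elementary inequalities $\lceil x\rceil\ge x$ and $\lceil x\rceil\ge1_{\{x>0\}}-|x|$. For any $\beta\in(0,1)$ they give
\[
\E\lceil\tfrac\tau2\zeta\rceil\ge(1-\beta)\frac\tau2\Big(\frac1n-C\delta\Big)+\beta\Big(c_1-\frac{C_1\tau}2\Big).
\]
Fix $\beta$ and $\delta$, depending only on $n$ and $\gamma$, so small that the right side is at least
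\[
\Big(1-\frac\gamma4\Big)\frac\tau{2n}+\beta c_1
\]
for all $\tau>0$. Then fix $\kappa$ so small that the constant $C(\kappa/\delta)^p$ in Lemma \ref{l:rough} is less than $\min\{\beta c_1,\gamma/(8n)\}$. Lemmas \ref{l:smooth} and \ref{l:rough} now show that for large $i$,
\[
\cN_q-\cN_\Sigma(\lambda)\ge\Big(1-\frac\gamma2\Big)\frac{\tau M_q}{2n}.
\]
By \eqref{mult} and \eqref{volume},
\[
\frac{\tau M_q}{2n}=(1+o(1))\frac\eps2\,\cN_q=(1+o(1))(1-\theta_i)\cN_q.
\]
This contradicts \eqref{contra}.
\end{proof}

\section{Polynomial growth harmonic functions}\label{s:poly}

Let $X$ be an $RCD(0,N)$ space, put $n=N-1$, and write $B_R=B_R(o)$. Suppose first that $\theta(X)>0$. Then $X$ is noncollapsed, and every tangent cone at infinity is a metric cone $C(\Sigma)$ over a noncollapsed $RCD(n-1,n)$ space $\Sigma$ with $\theta(\Sigma)=\theta(X)$ \cite{DPG16,DPG18,Ke1}.

Let $\varphi_j$ be an orthonormal basis of eigenfunctions of $\Sigma$. Write the eigenvalues as $\alpha_j(\alpha_j+n-1)$ with $\alpha_j\ge0$. By separation of variables, a harmonic function $u$ on a ball about the vertex of $C(\Sigma)$ is a sum of multiples of the functions $r^{\alpha_j}\varphi_j$; see \cite{Hu}. Therefore
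\begin{equation}\label{expansion}
I_u(R):=\fint_{B_R}u^2=\sum_jw_jR^{2\alpha_j},\qquad w_j\ge0 .
\end{equation}
The following lemma is due to Huang \cite{Hu} for manifolds. We include a proof, by the three circles argument of Ding and Xu \cite{Di,Xu}.

\begin{lem}\label{l:cone}
If $\theta(X)>0$ and $C(\Sigma)$ is the unique tangent cone of $X$ at infinity, then $\dim H^q(X)\le\cN_\Sigma(q(q+n-1))$.
\end{lem}

\begin{proof}
Choose $\beta>q$ so that no $\alpha_j$ lies in $(q,\beta]$. We claim that there is $R_0$ such that for all $R\ge R_0$ and all harmonic functions $u$ on $X$,
\begin{equation}\label{three}
I_u(2R)>4^\beta I_u(R)\quad\Longrightarrow\quad I_u(4R)>4^\beta I_u(2R).
\end{equation}
If not, take counterexamples with $R\to\infty$, normalize them by $I_u(2R)=1$, and rescale by $4R$. The Cheng--Yau estimate and Theorem \ref{t:stab}(b) give a harmonic function $u$ on the unit ball of $C(\Sigma)$ with
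\[
I_u(1)\le4^\beta,\qquad I_u(1/2)=1,\qquad I_u(1/4)\le4^{-\beta}.
\]
By \eqref{expansion},
\[
\sum_jw_j4^{-\alpha_j}\big(4^{\alpha_j-\beta}+4^{\beta-\alpha_j}-2\big)=4^{-\beta}I_u(1)+4^\beta I_u(1/4)-2\le0 .
\]
Since $\alpha_j\ne\beta$ for every $j$, all $w_j$ vanish. This contradicts $I_u(1/2)=1$, and proves the claim.

Let $u\in H^q(X)$. If the left inequality in \eqref{three} held for some $R\ge R_0$, iteration would contradict $q<\beta$. Thus $I_u(2R)\le4^\beta I_u(R)$ for all $R\ge R_0$. In particular, $I_\cdot(R)$ is positive definite on $H^q(X)$ for $R\ge R_0$.

Take $k$ elements of $H^q(X)$ that are orthonormal for $I_\cdot(R)$, rescale by $R$, and let $R\to\infty$. We obtain $k$ entire harmonic functions on $C(\Sigma)$ that are orthonormal for $I_\cdot(1)$ and satisfy $I_u(2^l)\le4^{\beta l}$ for all $l\ge0$. By \eqref{expansion}, they lie in the span of the $r^{\alpha_j}\varphi_j$ with $\alpha_j\le\beta$, that is, with $\alpha_j\le q$.
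\end{proof}

For $\theta(X)=0$ we use the determinant argument of \cite{CM98,Li}, in the form given in \cite{HKX}. We average over the radii in order to obtain a bound that is uniform in $X$.

\begin{lem}\label{l:collapsed}
For every $\eta>0$ there is $C(N,\eta)$ such that, if $\theta(X)=0$, then for all integers $q\ge1$,
\[
\dim H^q(X)\le C(N)\,\eta\, q^{N-1}+C(N,\eta).
\]
\end{lem}

\begin{proof}
Write $V_x(r)=m(B_r(x))$ and $|x|=d(x,o)$. By Theorems \ref{t:vol} and \ref{t:stab}, the normalized pointed $RCD(0,N)$ spaces $Y$ with $\Hm^N(Y)=0$ form a compact class. This class contains all tangent cones of $X$ at infinity. The quantity
\[
\Psi_Y(\rho)=\int_{B_3}\frac{\rho^N}{V_x(\rho)}\,dm(x)
\]
is continuous in $Y$. By Bishop--Gromov and \eqref{density}, it decreases to $0$ as $\rho\downarrow0$. Dini's theorem provides $\rho=\rho(N,\eta)\in(0,1)$ with $\Psi_Y(\rho)<\eta$ on the whole class. Therefore, in $X$,
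\begin{equation}\label{small}
\int_{B_{3R}}\frac{dm(x)}{V_x(\rho R)}\le\eta\rho^{-N}\qquad\text{for all large }R.
\end{equation}

Let $W\subset H^q(X)$ be a subspace of dimension $k\ge1$. Put $R_j=(1+1/q)^j$ and $Q_j(u,v)=\int_{B_{R_j}}uv\,dm$. Since $W$ is finite dimensional, $Q_j$ is an inner product on $W$ for large $j$. Let $T_j$ be the trace of $Q_j$ with respect to $Q_{j+1}$. By \eqref{mvi}, a $Q_{j+1}$-orthonormal basis $(u_l)$ satisfies
\[
\sum_lu_l(x)^2=\sup_{Q_{j+1}(u,u)=1}u(x)^2\le\frac{C}{V_x(R_{j+1}-|x|)}\qquad(x\in B_{R_j}).
\]
Hence
\[
T_j\le C\int_{B_{R_j}}\frac{dm(x)}{V_x(R_{j+1}-|x|)}.
\]

Consider $q$ consecutive indices $J\le j<J+q$, and put $R=R_J$. All the balls $B_{R_j}$ lie in $B_{3R}$. For fixed $x$, the $l$-th of these indices with $R_j>|x|$ satisfies $R_{j+1}-|x|\ge lR/q$. By Bishop--Gromov,
\[
\frac1{V_x(lR/q)}\le\frac{1+(\rho q/l)^N}{V_x(\rho R)}.
\]
Summing over $l$ and using \eqref{small}, we get for large $J$
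\begin{equation}\label{block}
\frac1q\sum_{j=J}^{J+q-1}T_j\le C\eta\,(q^{N-1}+\rho^{-N}).
\end{equation}

On the other hand, compute determinants in a fixed basis of $W$. The inequality of arithmetic and geometric means gives
\[
\frac{T_j}k\ge\Big(\frac{\det Q_j}{\det Q_{j+1}}\Big)^{1/k}.
\]
The growth assumption gives $(\det Q_j)^{1/k}\le C_WR_j^{2q+N}\le C_We^{(N+2)j}$. So the geometric mean of $T_{j_0},\dots,T_{j_1}$ has lower limit at least $ke^{-N-2}$ as $j_1\to\infty$. By \eqref{block}, $k\le C(N)\eta(q^{N-1}+\rho^{-N})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
If $\theta>0$, combine Lemma \ref{l:cone} with Theorem \ref{t:spec}, using $\theta(\Sigma)=\theta$ and $\cN_q=\dim H^q(\R^N)$. If $\theta=0$, apply Lemma \ref{l:collapsed} with $\eta$ small in terms of $N$ and $\gamma$. By \eqref{mult}, this gives $\dim H^q(X)\le\gamma\,\cN_q$ for $q\ge q_0(N,\gamma)$.
\end{proof}

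\begin{proof}[Proof of Corollary \ref{c:yau}]
An $N$-dimensional Alexandrov space with nonnegative curvature is an $RCD(0,N)$ space \cite{Pet,AGS}. Its tangent cone at infinity is unique, by the monotonicity of comparison angles. So it satisfies the hypotheses of Theorem \ref{t:main}.

Take $\gamma=\frac12$ in that theorem. This gives \eqref{yau} for $q\ge q_0(N)$. Equality forces $\theta=1$, and then $X$ is $\R^N$ by Theorem \ref{t:vol}(c). This proves (a).

For (b), only the finitely many integers $q<q_0(N)$ remain. As $\theta(\Sigma)\to1$, the cross section $\Sigma$ converges to $\Sp$. Its $(\cN_q+1)$-st eigenvalue then converges to $(q+1)(q+n)$, which is larger than $q(q+n-1)$. Hence $\cN_\Sigma(q(q+n-1))\le\cN_q$ for all these $q$ once $\theta\ge1-\eps_0(N)$. Lemma \ref{l:cone} completes the proof.
\end{proof}

\end{document}
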